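\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Convexity of singular strata and non-constant tangent cones along geodesics in Ricci flat limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the tangent cone can change along the interior of a minimizing geodesic in a non-collapsed limit of closed Ricci flat manifolds. In our examples no two points of the geodesic have isometric tangent cones. Thus Petrunin's theorem for Alexandrov spaces, which Colding and Naber showed to fail under a lower Ricci curvature bound, is not restored by the Einstein equation. The examples exist in every dimension at least eight, and eight is the smallest possible dimension for K\"ahler manifolds.

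They come from a regularity theorem for singular Calabi--Yau metrics along strata whose transversal cones vary in moduli. Under explicit hypotheses on these cones, we prove that the metric is smooth in the directions along the stratum. It follows that the stratum is locally convex, and that along it the geometry of small balls changes in a Lipschitz way.
\end{abstract}

\section{Introduction}

We first state the result on tangent cones and then the regularity theorem behind it. The geometric consequences of that theorem have short proofs, which we give as we go. The introduction ends with an outline of the main argument.

\subsection{Tangent cones along geodesics}

Petrunin \cite{Pn} proved Burago's conjecture that in an Alexandrov space all interior points of a minimizing geodesic have isometric tangent cones. For limits of manifolds with a lower Ricci curvature bound, Colding and Naber \cite{CN} proved that tangent cones taken along the same sequence of scales vary H\"older continuously along the interior of a limit geodesic. (A limit geodesic is a limit of minimizing geodesics of the approximating manifolds. Any two points are joined by one.) They also gave examples in which the cones do vary.

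Those examples are warped products, and they pay for the variation of the cone with a large amount of positive Ricci curvature. An Einstein metric has no such reserve, so it is natural to ask whether Petrunin's theorem holds for non-collapsed Einstein limits. By \cite{CN} it does hold along any limit geodesic that contains a regular point, since the whole interior is then regular. The question is therefore about geodesics in the singular set. Our main result answers it.

\begin{theorem}\label{t:main}
(Non-constant tangent cones). In every dimension at least $8$ there is a non-collapsed Gromov--Hausdorff limit $X$ of closed Ricci flat manifolds of bounded diameter, and a limit geodesic $\gamma:[0,\ell]\to X$, with the following property. The tangent cone at each point of $\gamma$ is unique, and for $s\ne s'$ the tangent cones at $\gamma(s)$ and $\gamma(s')$ are not isometric.

In dimension $8$ the approximating manifolds can be taken to be sextic hypersurfaces in $\PP^5$ with their Calabi--Yau metrics.
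\end{theorem}

Some restriction on the dimension is needed, as the following consequence of known results shows.

\begin{proposition}\label{p:low}
Let $X$ be a non-collapsed limit of manifolds with uniformly bounded Ricci curvature. Suppose that they have dimension at most $5$, or that they are K\"ahler of real dimension $6$. Then the tangent cone is constant along the interior of every limit geodesic.
\end{proposition}

\begin{proof}
A tangent cone at an interior point splits off a line, and in the K\"ahler case it splits off $\CC$ by \cite{CCT}. The singular set has codimension at least four by \cite{ChN}. Hence the cone is a product of a Euclidean space with $\RR^4/\Gamma$, where the order of $\Gamma$ is bounded by the non-collapsing, or it is Euclidean. There are finitely many such cones. The set of tangent cones at a point is connected, so the tangent cone is unique. By \cite{CN} it depends continuously on the interior point, so it is constant.
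\end{proof}

It is not hard to find Calabi--Yau varieties whose tangent cones vary along the singular set. The difficulty in Theorem \ref{t:main} is to show that a minimizing geodesic runs inside that set. For this we need precise information on the metric.

\subsection{The metric near a singular stratum}

By a \emph{Calabi--Yau limit} we mean a Gromov--Hausdorff limit $X$ of closed Ricci flat K\"ahler manifolds of complex dimension $n$, with bounded diameter and with K\"ahler class in $2\pi H^2(\mathbb{Z})$. Such a limit is non-collapsed. By Donaldson--Sun \cite{DS1}, $X$ is a normal projective variety with log terminal singularities, and its metric and algebraic singular sets agree. The regular set carries a Ricci flat K\"ahler metric $g$, with K\"ahler form $\omega$ and complex structure $J$. Near any point, $\omega^n=e^u(\sigma\wedge\bar\sigma)^{1/l}$, where $\sigma$ generates $lK_X$ and $u$ is bounded and pluriharmonic on the regular set. By the convexity theorem of \cite{CN}, $X$ is the completion of its regular set for the Riemannian distance.

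We write $d^cu=-\frac14\,du\circ J$ and $\Delta u=\tr_\omega dd^cu$. Thus $dd^c|t|^2$ is the Euclidean K\"ahler form.

\begin{definition}\label{d:ordinary}
Let $L\subset X$ be a smooth locally closed subvariety of dimension $k$, with ideal sheaf $I$, and set $m=n-k$. We call $L$ an \emph{ordinary stratum} if the following hold.
\begin{enumerate}
\item The normal cone $\operatorname{Spec}\bigoplus_j I^j/I^{j+1}$ is flat over $L$. Its fiber $C_t\subset\CC^N$ over $t\in L$ is the affine cone over a projectively normal Fano manifold $Y_t\subset\PP^{N-1}$.
\item Each $Y_t$ has a K\"ahler--Einstein metric and a finite automorphism group.
\item We have $-K_{Y_t}=\mu H$, where $H$ is the hyperplane class, and $\nu\equiv m/\mu>2$.
\end{enumerate}
\end{definition}

The manifolds $Y_t$ need not be isomorphic to one another. The first two conditions force $m\ge 3$, so the third is automatic when the blow-up of $L$ is crepant, which is the case $\mu=1$. By the Calabi ansatz each $C_t$ is a Ricci flat K\"ahler cone, on which the linear functions are homogeneous of degree $\nu$. The tangent cone of $X$ at $t\in L$ is $\CC^k\times C_t$. This follows from \cite{DS2}, \cite{LX} and \cite{LWX}, as we recall in Appendix \ref{s:first}.

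Near a point of $L$ we construct in Section \ref{ss:polar} polar coordinates
\[
(t,\rho,\theta)\in U=D\times(0,\rho_0)\times Z
\]
on $X\setminus L$. Here $D\subset\CC^k$ is a ball, $t$ is holomorphic and restricts to a chart of $L$, and $Z$ is the link of the cones $C_t$. The stratum corresponds to $\rho=0$. Fix a metric $g_Z$ on $Z$ and set
\[
\bar g=|dt|^2+d\rho^2+\rho^2g_Z\, .
\]
Norms $|\cdot|$ are taken with respect to $\bar g$. We write a tangent vector as $v=v'+v''$, with $v'$ tangent to $D$ and $v''$ tangent to $(0,\rho_0)\times Z$, and call $v''$ vertical. Finally, $\partial^\gamma$ denotes an iterated Lie derivative along the real coordinate fields of $D$.

\begin{theorem}\label{t:edge}
(Smoothness along the stratum). Let $L$ be an ordinary stratum of a Calabi--Yau limit. Near each point of $L$ there are $\alpha>0$, a potential $\varphi$ with $dd^c\varphi=\omega$, and smooth functions $\varphi_0(t)$ and $\varphi_1(t)>0$ such that, for all $\gamma$, $i$ and $j$,
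\begin{equation}\label{e:expansion}
\big|\partial^\gamma(\rho\partial_\rho)^i\nabla_Z^j\big(\varphi-\varphi_0(t)-\varphi_1(t)\rho^2\big)\big|_{g_Z}\le C\rho^{2+\alpha}\, .
\end{equation}
The metric $g$ is uniformly equivalent to $\bar g$, and every $\partial^\gamma g$ is bounded. The form $dd^c\varphi_0$ defines a K\"ahler metric $g_L$ on $L$, and
\begin{equation}\label{e:blocks}
|g(v',v')-g_L(v',v')|\le C\rho^2|v'|^2\, ,\qquad |g(v',v'')|\le C\rho\,|v'|\,|v''|\, .
\end{equation}
\end{theorem}

The closest earlier results are the following. Hein and Sun \cite{HS} proved that the metric converges to the cone at a polynomial rate for a large class of isolated singularities; see also \cite{ZhJ}. Chiu and Sz\'ekelyhidi \cite{CS} proved polynomial convergence of the potential at possibly non-isolated singularities whose germ is isomorphic to the tangent cone. That hypothesis fails when the $Y_t$ vary in moduli. For cone angles along a smooth divisor, smoothness in the tangential directions is due to Jeffres, Mazzeo and Rubinstein \cite{JMR}.

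A rate of convergence to the tangent cone is not enough for our purpose. What we need is the exact power $\rho^2$ in \eqref{e:blocks}. For instance, in the metric $(1-\rho^a)|dt|^2+d\rho^2+\rho^2g_Z$ with $0<a<2$, every segment of $\{\rho=0\}$ can be shortened by pushing it slightly off the stratum.

\subsection{Convexity of singular strata}

The regular set of a non-collapsed Einstein limit is convex by \cite{CN}. Theorem \ref{t:edge} gives a local counterpart for the singular set.

\begin{theorem}\label{t:convex}
(Convexity of ordinary strata). Let $L$ be an ordinary stratum of a Calabi--Yau limit $X$. Every point of $L$ has a neighborhood $V$ in $L$ such that any two points of $V$ are joined by a unique minimizing geodesic of $X$. This geodesic lies in $L$, is a geodesic of $g_L$, and is a limit geodesic.
\end{theorem}

\begin{proof}
Let $q_0,q_1\in L$ be close to the given point. Let $\ell$ be their distance in $X$ and $\ell_L$ their distance for $g_L$. Lift a curve of $D$ to $D\times\{\epsilon\}\times\{\theta\}$ and let $\epsilon\to0$. By \eqref{e:blocks} this shows that $\ell\le\ell_L$.

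Let $\gamma:[0,1]\to X$ be a minimizing geodesic of constant speed from $q_0$ to $q_1$. The functions $t$ and $\rho$ are Lipschitz along $\gamma$. We claim that, for some fixed $c>0$, almost everywhere
\begin{equation}\label{e:speed}
(1-C\rho^2)\,|\dot t|_{g_L}^2+c\,\dot\rho^2\le\ell^2\, .
\end{equation}
Indeed, \eqref{e:blocks} and the Cauchy--Schwarz inequality give
\[
g(v,v)\ge(1-C\rho^2)\,g_L(v',v')+c\,|v''|^2\, ,
\]
which proves \eqref{e:speed} where $\rho>0$. It also shows that $t$ is $(1+C\epsilon^2)$-Lipschitz on an $\epsilon$-ball centered on $L$. So at almost every time where $\rho=0$ we have $|\dot t|_{g_L}\le\ell$ and $\dot\rho=0$, and the claim follows.

In particular $|\dot t|^2_{g_L}\le2\ell^2$. Integrating \eqref{e:speed}, we get
\[
\int_0^1|\dot t|_{g_L}^2+c\int_0^1\dot\rho^2-2C\ell^2\int_0^1\rho^2\le\ell^2\le\ell_L^2\le\int_0^1|\dot t|_{g_L}^2\, .
\]
Since $\rho$ vanishes at both endpoints, $\int\dot\rho^2\ge\pi^2\int\rho^2$. Hence $\rho\equiv0$ as soon as $2C\ell^2<c\pi^2$. Equality then holds throughout, so $\gamma$ is a minimizing geodesic of $g_L$. It is unique if $V$ is small, and therefore coincides with a limit geodesic from $q_0$ to $q_1$.
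\end{proof}

Along these geodesics the H\"older estimate of \cite{CN} holds with exponent one, though with a constant that depends on $X$.

\begin{corollary}\label{c:lip}
For $q,q'$ in a small open subset of an ordinary stratum and for all small $r>0$,
\[
d_{GH}\big(B_r(q),B_r(q')\big)\le C\,r\,d(q,q')\, .
\]
\end{corollary}

\begin{proof}
The first derivatives $\partial g$ are bounded. Hence the translation in $t$ that takes $q$ to $q'$ is $(1+Cd(q,q'))$-bi-Lipschitz.
\end{proof}

Theorem \ref{t:main} follows by applying Theorem \ref{t:convex} to a sextic with a triple line; see Section \ref{s:examples}.

These results are narrower in scope than those of \cite{CN}, which hold for all limit spaces. Theorems \ref{t:edge} and \ref{t:convex} use the K\"ahler structure and the smoothness of the links. We do not decide whether Theorem \ref{t:main} holds in dimensions $6$ and $7$, or whether the topology of the tangent cone can change along a geodesic in an Einstein limit. Nor do we address uniqueness of tangent cones for general Einstein limits.

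\subsection{Outline of the proof of Theorem \ref{t:edge}}

The hypotheses of Definition \ref{d:ordinary} give a spectral gap: $C_t$ has no homogeneous harmonic function of degree in $(0,2]$. Up to second order, a bounded harmonic function on $\CC^k\times C_t$ is therefore a polynomial in $t$ plus a multiple of $\rho^2$. This is proved in Section \ref{s:prelim}, and it is the source of the power $\rho^2$.

In Section \ref{s:holder} we show that if the potential is close to $|t|^2+\rho^2$ at one small scale, then it is closer at the next. The scheme is that of Savin \cite{Sa}, Sz\'ekelyhidi \cite{Sz} and Chiu--Sz\'ekelyhidi \cite{CS}: one linearizes on the regular set and uses a barrier to prevent concentration on the singular set. Here the complex structure also varies, and we compare with models that solve the equation only approximately. The first scale is provided by Appendix \ref{s:first}. The outcome is that $g$ is H\"older continuous in a suitable sense.

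In Section \ref{s:tangential} we differentiate the Monge--Amp\`ere equation in $t$. When the $Y_t$ vary, the coordinate fields of $L$ have no holomorphic lifts. So derivatives of $J$ appear, and they produce terms that are bounded but have a direction-dependent limit at $L$. We prove a Schauder estimate, by the method of Caffarelli \cite{Ca}, in a class that allows such terms. It can then be applied to each $\partial^\gamma\varphi$ in turn.

\section{Polar coordinates and harmonic functions}\label{s:prelim}

Throughout Sections \ref{s:prelim}--\ref{s:tangential}, $L$ is an ordinary stratum and $p\in L$. Choose regular functions $t=(t_1,\dots,t_k)$ that vanish at $p$ and restrict to coordinates on $L$. Choose generators $x=(x_1,\dots,x_N)$ of $I$ that give a frame of $I/I^2$. We shrink the neighborhood of $p$ when needed.

\subsection{Polar coordinates and rescalings}\label{ss:polar}

Let $e_j$ be a local frame on $Z$. We call the real coordinate fields of $D$, together with $\rho\partial_\rho$ and the $e_j$, the \emph{polar frame}. Let $d\bar v$ be the volume form of $\bar g$, and set
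\[
\Phi=|t|^2+\rho^2\, .
\]

\begin{lemma}\label{l:polar}
The map $t$ can be completed to coordinates $(t,\rho,\theta)\in D\times(0,\rho_0)\times Z$ on $X\setminus L$ near $p$ with the following properties.
\begin{enumerate}
\item The matrix of $J$ in the polar frame is a smooth function of $(t,\rho^\nu,\theta)$ up to $\rho=0$. Its vertical block at $t=t_0$, $\rho=0$ is the complex structure of $C_{t_0}$, and for this structure $dd^c\rho^2$ is the Ricci flat cone metric.
\item Let $J_{t_0}$ be the product complex structure on $\CC^k\times C_{t_0}$ and let $\omega_{t_0}=dd^c_{t_0}\Phi$. Then $\omega^n=e^Gd\bar v$, where $G$ is smooth in $(t,\rho^\nu,\theta)$ up to $\rho=0$, and $e^{G(t_0,0,\cdot)}d\bar v=\omega_{t_0}^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde X$ be the blow-up of $L$. The exceptional divisor $E$ is a smooth family over $L$ with fibers $Y_t$. As $E$ is Cartier, $\tilde X$ is smooth near $E$. The total space of $\cO(E)|_{Y_t}=-H$ is the blow-up of $C_t$ at its vertex.

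Since $Y_t$ has no holomorphic vector fields, its K\"ahler--Einstein metric is unique and depends smoothly on $t$. Choose a smooth Hermitian metric on $\cO(E)$ whose curvature on each $Y_t$ is proportional to the K\"ahler--Einstein form. Set $\rho=|s_E|^{1/\nu}$, where $s_E$ is the section defining $E$. The same formula on $\cO(E)|_{Y_t}$ gives the radius function of the Calabi metric on $C_t$.

The real oriented blow-up of $\tilde X$ along $E$ is a manifold with boundary. On it, $(t,\rho^\nu)$ is a proper submersion near the fiber over $p$. A trivialization gives the coordinate $\theta$. Let $(t,y,z)$ be holomorphic coordinates on $\tilde X$ with $E=\{z=0\}$. The smooth vector fields tangent to the boundary are spanned by the polar frame, and also by the real and imaginary parts of $\partial_t$, $\partial_y$ and $z\partial_z$. This proves (1).

By adjunction the discrepancy of $E$ is $\mu-1$. A bounded pluriharmonic function extends smoothly across $E$. Hence $\omega^n$ is $|z|^{2\mu-2}$ times a smooth positive volume form on $\tilde X$. Since $\mu\nu=m$, this gives the smoothness of $G$.

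The form $e^{G(t_0,0,\cdot)}d\bar v$ is a limit of rescalings of $\omega^n$, so its Ricci form for $J_{t_0}$ vanishes. The logarithm of its ratio to $\omega_{t_0}^n$ is thus pluriharmonic. It depends only on $\theta$, so it is a constant, which is smooth in $t_0$. Multiplying $\rho$ by a positive function of $t$ makes this constant zero.
\end{proof}

For $t_0\in D$, $A\in GL_k(\CC)$ and $b>0$ define the \emph{rescaling}
\[
\delta=\delta_{t_0,A,b}:(t,\rho,\theta)\mapsto(t_0+At,\,b\rho,\,\theta)\, .
\]
Its size is $|\delta|=\|A\|+b$, and its scale $s=s(\delta)>0$ is given by $s^{2n}=|\det A|^2b^{2m}$. Let $Q_r=\{|t|<r,\ 0<\rho<r\}$.

\begin{lemma}\label{l:rescale}
If $|\delta|$ is small, then on $Q_1$ we have $s^{-2n}\delta^*\omega^n=e^F\omega_{t_0}^n$, and for all $l$
\begin{equation}\label{e:rescale1}
|\bar\nabla^l(\delta^*J-J_{t_0})|+|\bar\nabla^lF|\le C_l\,|\delta|\,\rho^{-l}\, .
\end{equation}
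Moreover, for every function of the form $P=q(t)+\rho^2h(\theta)$,
\begin{equation}\label{e:rescale2}
|dd^c_{\delta^*J}P-dd^c_{t_0}P|\le C\,|\delta|\,\|h\|_{C^2}\, .
\end{equation}
\end{lemma}

\begin{proof}
The vertical block of $J$ and the function $G$ are evaluated at $(t_0+At,(b\rho)^\nu,\theta)$. So they differ from their values at $(t_0,0,\theta)$ by $O(|\delta|)$, with all derivatives in the polar frame. The block of $\delta^*J$ that takes the fields of $D$ to vertical vectors carries a factor $A$. The other two blocks agree with those of $J_{t_0}$, because $t$ is holomorphic. This gives \eqref{e:rescale1}.

Let $S=\delta^*J-J_{t_0}$. Then $dt\circ S=0$, so the difference in \eqref{e:rescale2} equals $-\frac14d\big(d(\rho^2h)\circ S\big)$. Now use \eqref{e:rescale1}.
\end{proof}

Note that no relation between $A$ and $b$ is required.

\subsection{Harmonic functions on the tangent cones}

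Let $Z_t$ denote $Z$ with the metric of the link of $C_t$. A harmonic function of degree $a$ on $C_t$ corresponds to the eigenvalue $a(a+2m-2)$ of the Riemannian Laplacian of $Z_t$.

\begin{lemma}\label{l:gap}
There is $\beta\in(0,1)$ such that, for all $t\in D$, the first nonzero eigenvalue of $Z_t$ is at least $\lambda\equiv(2+\beta)(2m+\beta)$.
\end{lemma}

\begin{proof}
By continuity, and after shrinking $D$, it is enough to show that this eigenvalue exceeds $4m$. The link is a circle bundle over $Y_t$, and the induced metric on $Y_t$ has Einstein constant $2m$. Decompose each eigenspace under the circle action.

An invariant eigenfunction is an eigenfunction of $Y_t$. By the Lichnerowicz--Matsushima theorem a nonzero eigenvalue is then at least $4m$, and equality would give a nonzero holomorphic vector field.

Any other eigenfunction is, up to conjugation, a section of $jH$ with $j\ge1$. The Reeb field acts on it with weight $a=j\nu>2$. By the Bochner--Kodaira identity the Laplacian on such sections is $2\bar\partial^*\bar\partial+a(a+2m-2)$, so the eigenvalue exceeds $4m$.
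\end{proof}

From now on $\alpha=\beta/2$. Write $\Delta_{t_0}=\tr_{\omega_{t_0}}dd^c_{t_0}$, and let $\mathcal H$ be the space of functions
\begin{equation}\label{e:H}
P=\ell(t)+\langle St,t\rangle+c\rho^2\, ,\qquad \tr S+mc=0\, ,
\end{equation}
where $\ell$ is a pluriharmonic polynomial of degree at most two and $S$ is Hermitian. These functions are harmonic for every $\Delta_{t_0}$.

\begin{lemma}\label{l:harmonic}
Suppose that $\Delta_{t_0}u=0$ and $|u|\le1$ on $Q_1$. Then on $Q_{3/4}$ the function $u$ extends continuously to $\rho=0$, with a value $u(t,0)$ independent of $\theta$. There is $P\in\mathcal H$, with coefficients bounded by $C$, such that
\[
\sup_{Q_r}|u-P|\le Cr^{2+\beta}\qquad\text{for }r\le3/4\, .
\]
\end{lemma}

\begin{proof}
Let $\bar u(t,\rho)$ be the mean of $u$ over $Z_{t_0}$. Regard it as a function on a domain of $\RR^{2k}\times\RR^{2m}$ that is radial in the second variable. It is bounded and harmonic off $\RR^{2k}\times\{0\}$, so it is harmonic everywhere. Its Taylor polynomial $P$ of degree two lies in $\mathcal H$. It remains to show that $|u-\bar u|\le C\rho^{2+\beta}$ on $Q_{3/4}$.

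Let $W(t,\rho)$ be the $L^2$ norm of $u-\bar u$ on $Z_{t_0}$. By Lemma \ref{l:gap}, wherever $W>0$ we have $\mathcal LW\ge0$, where
\[
\mathcal L=\Delta_{\RR^{2k}}+\partial_\rho^2+\frac{2m-1}{\rho}\,\partial_\rho-\frac{\lambda}{\rho^2}\, .
\]
One computes that $\mathcal L\rho^{2+\beta}=0$, that $\mathcal L\rho^{-1}<0$, that $\mathcal L\rho^4$ is a positive multiple of $\rho^2$, and that $\mathcal L|t-t_1|^4\le C\rho^2$. So for a large constant $C_1$ the function
\[
w=|t-t_1|^4+(C_1+1)\rho^{2+\beta}-C_1\rho^4
\]
satisfies $\mathcal Lw\le0$ and $w\ge|t-t_1|^4+\rho^{2+\beta}$. Let $|t_1|\le4/5$. The maximum principle on $\{|t-t_1|\le1/10,\ \rho\le9/10\}$ gives $W\le Cw+a/\rho$ for every $a>0$. Hence $W(t_1,\rho)\le C\rho^{2+\beta}$. Interior estimates on balls of radius comparable to $\rho$ turn this into the pointwise bound.
\end{proof}

\section{H\"older continuity of the metric}\label{s:holder}

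In this section we obtain a second order expansion of a potential at every point of $L$ near $p$. By a potential we mean a function $\varphi$, defined on an open part of $U$, with $dd^c\varphi=\omega$.

\begin{definition}
Let $0<\epsilon,\kappa\le1$. A potential $\varphi$ on $\delta(Q_1)$ is \emph{$(\epsilon,\kappa)$-conical at $\delta$} if $|\delta|\le\kappa\epsilon$ and the function $\psi=s^{-2}\delta^*\varphi$ satisfies $|\psi-\Phi|\le\epsilon$ on $Q_1$.
\end{definition}

On $Q_1$ we take $d^c$ with respect to $\delta^*J$. By Lemma \ref{l:rescale},
\begin{equation}\label{e:MA}
(dd^c\psi)^n=e^{O(|\delta|)}(dd^c\Phi)^n\, ,\qquad dd^c\Phi=\omega_{t_0}+O(|\delta|)\, .
\end{equation}
These estimates hold uniformly on $Q_1$, and with all derivatives on compact subsets.

\subsection{Improvement from one scale to the next}

The first lemma is the usual application of Savin's theorem; compare Lemma 3.3 of \cite{CS}.

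\begin{lemma}\label{l:savin}
For each compact $K\subset Q_1$ there is $\epsilon(K)>0$ with the following property. If $\varphi$ is $(\epsilon,1)$-conical at $\delta$ and $\epsilon\le\epsilon(K)$, then $\|\psi-\Phi\|_{C^l(K)}\le C(K,l)\,\epsilon$ for all $l$.
\end{lemma}

\begin{proof}
Cover $K$ by small balls. On each ball, by \eqref{e:MA} and the implicit function theorem, the equation for $\psi$ has a solution $\Phi'$ with $\Phi'-\Phi=O(\epsilon)$ in every $C^l$. Savin's theorem \cite{Sa} says that a solution sufficiently close to $\Phi'$ in $C^0$ is close to it in $C^{2,1/2}$ on a smaller ball. Then $\psi-\Phi'$ solves a linear uniformly elliptic equation with H\"older coefficients, and the Schauder estimates give the claim.
\end{proof}

Next we note that the stratum can be ignored in the maximum principle. Let $T=\{|t-t_1|\le\zeta,\ 0<\rho\le\eta\}\subset Q_1$, and let $\partial T$ be the part of $T$ where $|t-t_1|=\zeta$ or $\rho=\eta$.

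\begin{lemma}\label{l:max}
Let $\psi_1,\psi_2$ be smooth and bounded on $T$. Suppose either that $dd^c\psi_1\ge0$ and $(dd^c\psi_1)^n>(dd^c\psi_2)^n$, or that $\Delta\psi_1>\Delta\psi_2$. Then $\sup_T(\psi_1-\psi_2)=\sup_{\partial T}(\psi_1-\psi_2)$.
\end{lemma}

\begin{proof}
The function $\chi=\delta^*\log|x|^2$ is plurisubharmonic, bounded above, and tends to $-\infty$ as $\rho\to0$. So for $a>0$ the function $\psi_1+a\chi-\psi_2$ attains its maximum on $T$. At an interior maximum we would have $dd^c\psi_1\le dd^c\psi_2$, contrary to either hypothesis. Now let $a\to0$.
\end{proof}

\begin{proposition}\label{p:improve}
There are $\tau,\kappa,\epsilon_0\in(0,1)$ and $C$ with the following property. Suppose that $\varphi$ is $(\epsilon,\kappa)$-conical at $\delta=\delta_{t_0,A,b}$, with $\epsilon\le\epsilon_0$. Then there is $P\in\mathcal H$ as in \eqref{e:H}, with coefficients bounded by $C$, such that $\varphi-\epsilon s^2\,\ell\circ\delta^{-1}$ is $(\tau^\alpha\epsilon,\kappa)$-conical at $\delta'=\delta_{t_0,A',b'}$, where
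\[
A'=\tau Ae^{-\epsilon S/2}\, ,\qquad b'=\tau be^{-\epsilon c/2}\, .
\]
Moreover $s(\delta')=\tau s(\delta)$.
\end{proposition}

\begin{proof}
The last statement follows from $\tr S+mc=0$. With $C$ from Lemma \ref{l:harmonic}, fix $\tau<1/4$ so that $C(2\tau)^{2+\beta}\le\frac12\tau^{2+\alpha}$. Suppose that the proposition fails along a sequence with $\epsilon_i,\kappa_i\to0$. We may assume that the centers converge to some $t_\infty$. Set $u_i=(\psi_i-\Phi)/\epsilon_i$, so that $|u_i|\le1$. By Lemma \ref{l:savin} a subsequence converges, smoothly on compact subsets of $Q_1$, to a function $u$. Since $|\delta_i|=o(\epsilon_i)$, equation \eqref{e:MA} gives $\Delta_{t_\infty}u=0$.

We claim that $u_i\to u$ uniformly on $Q_{1/2}$. Fix $a>0$. By Lemma \ref{l:harmonic} there is $\zeta\in(0,1/4)$ such that $|u-u(t_1,0)|\le a$ on $\{|t-t_1|\le\zeta,\ \rho\le\zeta\}$ whenever $|t_1|\le1/2$. Choose $\eta\le\zeta$ with $2(k+1)\eta^2\le a\zeta^2$. On the corresponding tube $T$ consider
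\begin{equation}\label{e:barrier}
w=2a+\frac{2}{\zeta^2}\Big(|t-t_1|^2+(k+1)(\eta^2-\rho^2)\Big)\, .
\end{equation}
Then $\Delta_{t_0}w=-\sigma$ for a constant $\sigma>0$ independent of $t_0$. For large $i$, uniformly in $t_1$, we have on $\partial T$
\begin{equation}\label{e:trap}
|u_i-u(t_1,0)|\le w\, .
\end{equation}
Indeed, $w\ge2$ where $|t-t_1|=\zeta$, and $u_i\to u$ uniformly where $\rho=\eta$.

By \eqref{e:rescale2} and \eqref{e:MA}, the functions $\Phi\pm\epsilon_iw$ are plurisubharmonic for large $i$, and uniformly on $T$
\[
\big(dd^c(\Phi\pm\epsilon_iw)\big)^n=\big(1\mp\sigma\epsilon_i+o(\epsilon_i)\big)\,(dd^c\psi_i)^n\, .
\]
Lemma \ref{l:max} therefore extends \eqref{e:trap} to all of $T$. Taking $t=t_1$ gives $|u_i-u|\le4a$ on $Q_{1/2}\cap\{\rho\le\eta\}$. This proves the claim.

Now let $P$ be given by Lemma \ref{l:harmonic} for $u$. On $Q_{2\tau}$ we have, for large $i$,
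\[
\big|\psi_i-\epsilon_i\ell-\langle e^{\epsilon_iS}t,t\rangle-e^{\epsilon_ic}\rho^2\big|\le\epsilon_i\big(\tfrac12\tau^{2+\alpha}+o(1)\big)\le\tau^{2+\alpha}\epsilon_i\, .
\]
After rescaling by $\delta_i'$ this is the required bound on the potential. Also $|\delta_i'|\le\tau^\alpha|\delta_i|\le\kappa_i\tau^\alpha\epsilon_i$ for large $i$. So the conclusion holds for large $i$, a contradiction.
\end{proof}

\subsection{H\"older classes and the expansion of the potential}

Call a tensor a \emph{model} if its coefficients depend only on $\theta$ in the frame formed by the fields of $D$, $\partial_\rho$ and $\rho^{-1}e_j$. Set $d_{t_0}=|t-t_0|+\rho$. In the next definition the estimates are required for all $l\ge0$ and all small $d_{t_0}$, locally uniformly in $t_0\in D$.

\begin{definition}\label{d:classes}
A smooth tensor $T$ on $U$ is in $\cA$ if for each $t_0$ there is a model $T_{t_0}$ with
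\begin{equation}\label{e:A}
|\bar\nabla^lT_{t_0}|\le C_l\,\rho^{-l}\, ,\qquad|\bar\nabla^l(T-T_{t_0})|\le C_l\,d_{t_0}^{\,\alpha}\,\rho^{-l}\, .
\end{equation}
A smooth function $u$ on $U$ is in $\cB$ if for each $t_0$ there is $P_{t_0}=q(t)+\rho^2h(\theta)$ with
\begin{equation}\label{e:B}
|\bar\nabla^l(u-P_{t_0})|\le C_l\,\rho^{2+\alpha-l}\qquad\text{where }|t-t_0|\le\rho\, .
\end{equation}
Here $q$ is a polynomial of degree at most two with bounded coefficients, and $h$ is bounded in every $C^l(Z)$.
\end{definition}

It is enough to check \eqref{e:A} where $|t-t_0|\le\rho$. Indeed, comparing $T_{t_0}$ and $T_{t_1}$ on the set $t=t_1$, $\rho=|t_1-t_0|$ then gives, by homogeneity, $|\bar\nabla^l(T_{t_1}-T_{t_0})|\le C_l|t_1-t_0|^\alpha\rho^{-l}$ everywhere.

The class $\cA$ is closed under tensor products and contractions, and under inversion of tensors with bounded inverse. It contains the smooth functions of $(t,\rho^\nu,\theta)$. By Lemma \ref{l:polar} it contains every $\partial^\gamma J$.

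\begin{lemma}\label{l:AB}
If $u\in\cB$, then $u$ and its first derivatives in $t$ are locally bounded up to $\rho=0$, and $d(du\circ\partial^\gamma J)\in\cA$ for every $\gamma$.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{e:B} on the slice $t=t_0$. For the second, let $S=\partial^\gamma J$. Since $t$ is holomorphic, $d(dq\circ S)$ is a constant form, which vanishes if $\gamma\ne0$. Where $|t-t_0|\le\rho$, estimates \eqref{e:A} and \eqref{e:B} give
\[
d\big(d(u-q)\circ S\big)=d\big(d(\rho^2h)\circ S_{t_0}\big)+O(\rho^\alpha)\, ,
\]
with the corresponding bounds on all derivatives. The first term on the right is a model.
\end{proof}

\begin{theorem}\label{t:holder}
After shrinking $U$, there is a potential $\varphi\in\cB$. Its expansion at $t_0$ has the form
\begin{equation}\label{e:model}
P_{t_0}=\ell_{t_0}(t)+|A_{t_0}^{-1}(t-t_0)|^2+b_{t_0}^{-2}\rho^2\, ,
\end{equation}
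where $\ell_{t_0}$ is pluriharmonic and $A_{t_0}^{\pm1}$, $b_{t_0}^{\pm1}$ are bounded. In particular $g$ is uniformly equivalent to $\bar g$, and $g,g^{-1}\in\cA$.
\end{theorem}

\begin{proof}
By Proposition \ref{p:first} there is a potential $\varphi$ that is $(\epsilon_0/4,\kappa)$-conical at some $\delta_{0,A,b}$. From now on constants may depend on $A$ and $b$. Let $t_0=At_1$ with $|t_1|\le1/2$. After subtracting an affine function of $t$, the potential is $(\epsilon_0,\kappa)$-conical at $\delta_{t_0,A/2,b/2}$.

Iterate Proposition \ref{p:improve}. We get rescalings $\delta_{t_0,A_j,b_j}$ of scale $s_j=\tau^js_0$, with errors $\epsilon_j=\tau^{j\alpha}\epsilon_0$. The quotients $A_j/s_j$ and $b_j/s_j$ converge at the rate $\tau^{j\alpha}$ to limits $A_{t_0}$ and $b_{t_0}$. These limits and their inverses are bounded uniformly in $t_0$. The polynomial subtracted at step $j$, expanded about $t_0$, has coefficients $O(\tau^{j(2+\alpha-i)})$ in degree $i$. So these polynomials are summable, and with $P_{t_0}$ as in \eqref{e:model} we obtain
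\[
|\varphi-P_{t_0}|\le C\,d_{t_0}^{\,2+\alpha}\, .
\]
Thus $\varphi-\ell_{t_0}$ is $(Cr^\alpha,1)$-conical at $\delta_{t_0,rA_{t_0},rb_{t_0}}$ for all small $r$. Lemma \ref{l:savin}, applied with a fixed compact set, now gives \eqref{e:B}.

By Lemma \ref{l:AB} and its proof, $\omega\in\cA$ with model $dd^c_{t_0}P_{t_0}$. These models are uniformly positive, which gives the last statement.
\end{proof}

\section{Derivatives along the stratum}\label{s:tangential}

In this section we finish the proof of Theorem \ref{t:edge}. Throughout, $\varphi$ is the potential of Theorem \ref{t:holder}.

\subsection{A Schauder estimate}

\begin{proposition}\label{p:schauder}
Let $u$ be smooth on $U$ and locally bounded up to $\rho=0$. If $\Delta u\in\cA$, then $u\in\cB$.
\end{proposition}

\begin{proof}
Fix $t_0$; all constants will be locally uniform in $t_0$. Change coordinates by $\delta_{t_0,A_{t_0},b_{t_0}}$, so that $t_0$ becomes the origin and the model of $\omega$ there is $\omega_{t_0}$. Write $d_0=|t|+\rho$. For $P=q+\rho^2h$ with $q$ of degree at most two, Theorem \ref{t:holder} and \eqref{e:rescale2} give
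\begin{equation}\label{e:freeze}
|\Delta P-\Delta_{t_0}P|\le C\big(|\mathrm{Hess}\,q|+\|h\|_{C^2}\big)\,d_0^{\,\alpha}\, .
\end{equation}
Let $f(\theta)$ be the model of $\Delta u$ at $t_0$. By Lemma \ref{l:gap}, $4m$ is a definite distance away from the spectrum of $Z_{t_0}$. So we can solve $\Delta_{t_0}(\rho^2h)=f$ with $h$ bounded in every $C^l$. The function $u_0=u-\rho^2h$ then satisfies $|\Delta u_0|\le Cd_0^{\,\alpha}$.

Let $\tau$ be as in Proposition \ref{p:improve}. We claim that there are $\kappa',r_0>0$ with the following property. Suppose that $r\le r_0$ and that
\[
|v|\le M\, ,\qquad r^2|\Delta v|\le\kappa'M\qquad\text{on }Q_r\, .
\]
Then there is $P\in\mathcal H$ with $|P|\le CM$ on $Q_r$ and $|v-P|\le\tau^{2+\alpha}M$ on $Q_{\tau r}$.

If not, rescale a sequence of counterexamples to $Q_1$, with centers converging to some $t_\infty$. We get functions $v_i$ with $|v_i|\le1$ and $\Delta_iv_i\to0$ uniformly, where $\Delta_i$ is the Laplacian of the rescaled metric. A subsequence converges on compact subsets of $Q_1$ to a $\Delta_{t_\infty}$-harmonic function $v$. By \eqref{e:freeze}, the barrier \eqref{e:barrier} satisfies $\Delta_iw\to-\sigma$ uniformly on $T$. So the argument for \eqref{e:trap}, with the linear case of Lemma \ref{l:max}, shows that $v_i\to v$ uniformly on $Q_{1/2}$. Lemma \ref{l:harmonic} now gives a contradiction, and the claim follows.

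Set $r_j=\tau^jr_0$. We construct $P_j\in\mathcal H$ such that $u_j=u_0-\sum_{i<j}P_i$ satisfies
\[
|u_j|\le M_0r_j^{2+\alpha}\, ,\qquad|P_j|\le CM_0r_j^{2+\alpha}\qquad\text{on }Q_{r_j}\, .
\]
Suppose that the $P_i$ have been found for $i<j$. The second order coefficients of their sum are at most $CM_0r_0^\alpha$. So by \eqref{e:freeze},
\[
|\Delta u_j|\le C(1+M_0r_0^\alpha)\,r_j^\alpha\qquad\text{on }Q_{r_j}\, .
\]
If we first decrease $r_0$ and then take $M_0$ large, this is at most $\kappa'M_0r_j^\alpha$, and the bound on $u_0$ holds as well. The claim then provides $P_j$.

Summing, we find $P_\infty\in\mathcal H$ with $|u_0-P_\infty|\le Cd_0^{\,2+\alpha}$. The function $\Delta(u_0-P_\infty)$ satisfies \eqref{e:A} at $t_0$ with model zero. Interior Schauder estimates on balls of radius comparable to $\rho$ therefore give \eqref{e:B}, with expansion $P_\infty+\rho^2h$.
\end{proof}

\subsection{Proof of Theorem \ref{t:edge}}

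We show by induction on $|\gamma|$ that
\begin{equation}\label{e:induction}
\partial^\gamma\varphi\in\cB\, ,\qquad\partial^\gamma\omega\in\cA\, .
\end{equation}
For $\gamma=0$ this is Theorem \ref{t:holder}. Assume it for all orders less than $|\gamma|$. Differentiating $\omega=-\frac14d(d\varphi\circ J)$ gives
\begin{equation}\label{e:diffomega}
\partial^\gamma\omega=dd^c(\partial^\gamma\varphi)-\frac14\sum_{\gamma'<\gamma}\binom{\gamma}{\gamma'}\,d\big(d(\partial^{\gamma'}\varphi)\circ\partial^{\gamma-\gamma'}J\big)\, .
\end{equation}
By Lemma \ref{l:AB} the sum is in $\cA$.

Next differentiate $\omega^n=e^Gd\bar v$, noting that $d\bar v$ does not depend on $t$. This expresses $n\,\omega^{n-1}\wedge\partial^\gamma\omega$ as $\partial^\gamma(e^G)\,d\bar v$ plus products of derivatives of $\omega$ of lower order. All these terms are in $\cA$. Together with \eqref{e:diffomega}, this shows that
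\[
\Delta(\partial^\gamma\varphi)\in\cA\, .
\]
The function $\partial^\gamma\varphi$ is a first derivative in $t$ of an element of $\cB$, so it is locally bounded. Proposition \ref{p:schauder} gives $\partial^\gamma\varphi\in\cB$, and then \eqref{e:diffomega} gives $\partial^\gamma\omega\in\cA$. This proves \eqref{e:induction}. In particular every $\partial^\gamma g$ is bounded near $p$.

Now restrict \eqref{e:B} to the slices $t=t_0$. We obtain functions $a_\gamma$ and $h_\gamma$ with
\[
\partial^\gamma\varphi=a_\gamma(t)+\rho^2h_\gamma(t,\theta)+O(\rho^{2+\alpha})\, .
\]
The error keeps its size under $\rho\partial_\rho$ and $\nabla_Z$. So as $\rho\to0$, all $t$-derivatives of $\varphi$ converge locally uniformly. Hence $\varphi_0=a_0$ is smooth and $a_\gamma=\partial^\gamma\varphi_0$. The same argument applies to $\rho^{-2}(\varphi-\varphi_0)$. By \eqref{e:model} its limit $\varphi_1=h_0=b_t^{-2}$ is positive and independent of $\theta$. It is therefore a smooth function of $t$, and $h_\gamma=\partial^\gamma\varphi_1$. This proves \eqref{e:expansion}.

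Finally, all derivatives of $\varphi-\varphi_0$ in the polar frame are $O(\rho^2)$. The matrix of $J$ and its derivatives are bounded in that frame. So the tensor
\[
g-g_L=dd^c(\varphi-\varphi_0)(\cdot,J\cdot)
\]
has coefficients $O(\rho^2)$ in the polar frame. The vertical members of this frame have length comparable to $\rho$, and \eqref{e:blocks} follows. Since $g\ge C^{-1}\bar g$, letting $\rho\to0$ in \eqref{e:blocks} shows that $g_L$ is positive definite. \qed

\section{Examples}\label{s:examples}

In this section we prove Theorem \ref{t:main}. We first construct a Calabi--Yau limit with an ordinary stratum, and then choose a geodesic in it.

\subsection{A sextic with a triple line}

Let $X\subset\PP^5$ be a general sextic with multiplicity three along a line $\Lambda$. In affine coordinates $(t,x)\in\CC\times\CC^4$ with $\Lambda=\{x=0\}$, its equation is
\[
f_t(x)+O(|x|^4)=0\, .
\]
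Here $f_t$ is a cubic form whose coefficients are general cubic polynomials in $t$.

Let $E$ be the exceptional divisor of the blow-up of $\PP^5$ along $\Lambda$. The canonical class of the blow-up is $-6H+3E$, and the system $|6H-3E|$ has no base points. By Bertini's theorem and adjunction, the strict transform of $X$ is smooth with trivial canonical bundle. So $X$ is singular only along $\Lambda$, hence normal, and it has a crepant resolution. Thus $X$ has canonical singularities and trivial canonical bundle.

We use the following result of Rong--Zhang \cite{RZ} and Donaldson--Sun \cite{DS1}; see also \cite{ZhY}. Suppose that a variety with these properties is the central fiber of a polarized flat family of smooth Calabi--Yau manifolds. Then their Ricci flat metrics have bounded diameter and converge to a Calabi--Yau limit whose underlying variety is the central fiber. Applied to a general pencil of sextics through $X$, this makes $X$ a Calabi--Yau limit of smooth sextics.

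Let $L\subset\Lambda$ be the set of $t\in\CC$ for which the cubic surface $Y_t=\{f_t=0\}\subset\PP^3$ is smooth. Over $L$ the normal cone is the flat family $\{f_t(x)=0\}$. A smooth cubic surface has a finite automorphism group, and it has a K\"ahler--Einstein metric by Tian \cite{Ti}. Also $-K_{Y_t}=H$, so $m=3$ and $\nu=3$. Hence $L$ is an ordinary stratum, and the tangent cone at $t\in L$ is $\CC\times C_t$.

\subsection{Proof of Theorem \ref{t:main}}

\begin{lemma}\label{l:distinct}
Let $t,t'\in L$. If $\RR^j\times C_t$ and $\RR^j\times C_{t'}$ are isometric, then $Y_{t'}$ is isomorphic to $Y_t$ or to its complex conjugate.
\end{lemma}

\begin{proof}
The cone $C_t$ is not flat, since $Y_t$ is not $\PP^2$. So the singular set of $\RR^j\times C_t$ is $\RR^j\times\{0\}$, and $C_t$ is a fiber of the nearest point projection onto it. Hence $C_t$ and $C_{t'}$ are isometric, by a map that is smooth away from the vertex.

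The link of $C_t$ has finite fundamental group. By Gallot's theorem \cite{Ga}, a non-flat cone over a closed manifold has irreducible holonomy. Applying this to the universal cover shows that the restricted holonomy of $C_t$ is irreducible. As $C_t$ is Ricci flat and K\"ahler of complex dimension three, this holonomy is $SU(3)$. So the only parallel complex structures are $\pm J$, and the isometry is holomorphic or antiholomorphic. It commutes with dilations, so it descends to the quotients $Y_t$ and $Y_{t'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The moduli space of smooth cubic surfaces is an affine variety of dimension four, defined over $\RR$. Choose a non-constant regular function $\iota$ on it that is defined over $\RR$. The function $t\mapsto\iota(Y_t)$ is non-constant for a suitable pencil $f_t$, and hence for general $X$. By Lemma \ref{l:distinct}, its real part takes the same value at points with isometric tangent cones.

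Choose a point of $L$ and a direction in which $\operatorname{Re}\iota(Y_t)$ has nonzero derivative. Let $\gamma$ be a short geodesic of $g_L$ in that direction. By Theorem \ref{t:convex}, $\gamma$ is minimizing in $X$ and is a limit geodesic. The function $\operatorname{Re}\iota(Y_t)$ is strictly monotone along $\gamma$, so the tangent cones at distinct points of $\gamma$ are not isometric.

This proves the theorem in dimension $8$. In higher dimensions take the product with a fixed flat torus and use Lemma \ref{l:distinct} again.
\end{proof}

\begin{remark}
The same construction applies to hypersurfaces of degree $k+5$ in $\PP^{k+4}$ that are triple along a linear $\PP^k$. For $k=4$ it gives a convex subset of a Ricci flat limit whose tangent cones run through an open subset of the moduli space of cubic surfaces.
\end{remark}

\appendix

\section{The first scale}\label{s:first}

This appendix provides the starting point for the iteration in Section \ref{s:holder}. Let $p$ be a point of a Calabi--Yau limit $X$, let $r_i=2^{-i/2}$, and let $B_r=B_r(p)$. The tangent cone at $p$ is unique by \cite{DS2}. Convergence of functions below means locally uniform convergence as $(X,r_i^{-1}d,p)$ converges to this cone, after passing to a subsequence. For $f\in\cO_{X,p}$ set
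\[
\operatorname{ord}(f)=\lim_{r\to0}\frac{\log\sup_{B_r}|f|}{\log r}\, .
\]
We use three known facts.

\begin{enumerate}
\item[(A)] Let $v$ be a valuation centered at $p$ whose graded ring is the coordinate ring of a Ricci flat K\"ahler cone $\cC$, graded by degree of homogeneity. Then $v=\operatorname{ord}$, and the tangent cone at $p$ is holomorphically isometric to $\cC$.

\item[(B)] Let $f=(f_1,\dots,f_j)$ be germs such that every nontrivial linear combination has order $a$. Then there are matrices $N_i$, all of whose singular values are $r_i^{-a+o(1)}$, such that $N_if$ converges to $j$ linearly independent homogeneous holomorphic functions of degree $a$.

\item[(C)] There are continuous functions $\varphi_i$ on $B_{3r_i}$, with $dd^c\varphi_i=r_i^{-2}\omega$ on the regular set, that converge to the squared distance from the vertex.
\end{enumerate}

For (A), both $v$ and $\operatorname{ord}$ are K-semistable valuations of log discrepancy $n$, and there is only one such valuation; see Theorems 1.1 and 1.3--1.5 of \cite{LX}. The tangent cone is then a K-polystable degeneration of the K-polystable cone $\cC$, so it is isomorphic to $\cC$ by \cite{LWX}. The cone metric is unique up to automorphisms by \cite{DS2}. These arguments are local; see \cite{CS} and \cite{Su} for the statements in the setting of polarized limits. Fact (B) follows from the existence of adapted sequences of bases in Section 3 of \cite{DS2}. Fact (C) comes from the peak sections of \cite{DS1}; see Section 3 of \cite{LS}.

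\begin{proposition}\label{p:first}
Let $p$ be a point of an ordinary stratum. Then the tangent cone at $p$ is $\CC^k\times C_p$. For all $\epsilon,\kappa\in(0,1]$ there is a potential that is $(\epsilon,\kappa)$-conical at some rescaling centered at $p$.
\end{proposition}

\begin{proof}
Write $Y=Y_p$, and let $\mathcal I_e(Y)$ be the space of forms of degree $e$ that vanish on $Y$.

\emph{The tangent cone.} For each $j$ choose monomials of degree $j$ in $x$ that form a basis of $\cO(C_p)$ in that degree. By flatness they form a frame of $I^j/I^{j+1}$ near $p$. So every germ at $p$ has a unique formal expansion in products of these monomials with monomials in $t$. Give $t$ weight $1$ and $x$ weight $\nu$. For $F\in\mathcal I_e(Y)$ we have
\begin{equation}\label{e:relation}
F(x)\in(t)\,I^e+I^{e+1}\, .
\end{equation}
Hence the graded ring of the weight filtration is $\CC[t]\otimes\cO(C_p)$. This is a domain, so the filtration comes from a valuation. By (A) that valuation is $\operatorname{ord}$, and the tangent cone is $\cC=\CC^k\times C_p$. Denote the coordinates on $\cC$ by $(\hat t,\hat x)$ and the radius of $C_p$ by $\hat\rho$.

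\emph{Convergence of the coordinates.} The functions of degree one on $\cC$ are the linear functions of $\hat t$. So by (B) there are matrices $A_i\to0$ with $A_i^{-1}t\to\hat t$. Likewise $N_ix\to M\hat x+\pi(\hat t)$, where $M$ is a matrix and $\pi$ is a polynomial map.

Points of $L$ are singular, so by $\epsilon$-regularity their limits lie in $\CC^k\times\{0\}$. On $L\cap B_{r_i}$ the map $A_i^{-1}t$ is an open embedding, and on the boundary of this set its norm tends to one. Its image therefore contains the ball of radius $1/2$. Since $x=0$ on $L$, it follows that $\pi=0$. So $M$ is invertible, and we may assume that $N_ix\to\hat x$.

We now show that the $N_i$ can be taken to be scalars. Fix $e$ so large that $\mathcal I_e(Y)$ cuts out $Y$, and let $F_i\in\mathcal I_e(N_iY)$ have norm one. Apply \eqref{e:relation} to $F_i\circ N_i$. On $B_{r_i}$ this gives
\[
|F_i(N_ix)|\le C\,\|N_i\|^e\,|x|^e\,(|t|+|x|)\le r_i^{1+o(1)}\, .
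\]
So every limit of the $F_i$ vanishes on $C_p$. By equality of dimensions, $\mathcal I_e(N_iY)\to\mathcal I_e(Y)$ in the Grassmannian.

An orbit of the algebraic group $PGL_N(\CC)$ is locally closed, and is homeomorphic to the quotient by the stabilizer. The stabilizer of $Y$ is finite. So along a subsequence the classes $[N_i]$ converge to an automorphism of $Y$. This automorphism preserves the K\"ahler--Einstein metric and thus lifts to a linear isometry of $C_p$. Changing the identification of the tangent cone by this isometry, we find scalars $c_i$ with $|c_i|\to\infty$ and $c_ix\to\hat x$.

Set $b_i=|c_i|^{-1/\nu}$ and $\delta_i=\delta_{0,A_i,b_i}$, so that $|\delta_i|\to0$. The ratio $\rho^\nu/|x|$ extends to a positive continuous function on the blow-up $\tilde X$, and on $Y$ it equals $\hat\rho^\nu/|\hat x|$. Hence $\rho/b_i\to\hat\rho$. Therefore $\Phi\circ\delta_i^{-1}$ converges to the squared distance from the vertex of $\cC$.

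\emph{Convergence of the potentials.} The set $\delta_i(Q_1)$ is connected, has $p$ in its closure, and on it $\Phi\circ\delta_i^{-1}<2$. On $\partial B_{2r_i}$ this function tends to $4$. So $\delta_i(Q_1)\subset B_{2r_i}$ for large $i$. By (C), $\psi_i=\delta_i^*\varphi_i\to\Phi$ uniformly on $Q_1$.

It remains to compare $r_i$ with the scale $s_i=s(\delta_i)$. By Lemma \ref{l:rescale},
\[
(dd^c\psi_i)^n=(s_i/r_i)^{2n}e^{o(1)}(dd^c\Phi)^n\, .
\]
Take a closed ball in $Q_1$ and a smooth function $\chi\ge0$ on it that vanishes only at the center. For small $a>0$ and large $i$, the function $\psi_i-\Phi-a\chi$ has an interior maximum and $\psi_i-\Phi+a\chi$ has an interior minimum. Evaluating the equation at these points gives $|(s_i/r_i)^{2n}-1|\le Ca+o(1)$. Hence $s_i/r_i\to1$, and for large $i$ the potential $r_i^2\varphi_i$ is $(\epsilon,\kappa)$-conical at $\delta_i$.
\end{proof}

\end{document}
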